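\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Aone}{\mathbb{A}^1}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Mst}{\mathfrak{M}}
\newcommand{\Wey}{\mathfrak{S}}
\newcommand{\Ho}{\mathcal{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\kac}{\mathtt{a}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\BM}{\mathrm{BM}}
\DeclareMathOperator{\HO}{H}
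\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\BPS}{BPS}
\DeclareMathOperator{\Kac}{Kac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pure}{pure}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Loc}{Loc}

\title{BPS cohomology of multiplicative preprojective algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every quiver and every dimension vector, we determine how the cohomology of the stack of representations of a multiplicative preprojective algebra depends on the deformation parameter. This cohomology is a symmetric algebra on BPS cohomology groups. We show that these groups are of Hodge--Tate type, and that their Hodge numbers are the same at all admissible parameters, although the admissible parameters form a disconnected set in general. For surface groups we obtain Davison's conjectured isomorphism of mixed Hodge structures relating character stacks to twisted character varieties.

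We then prove the purity conjecture for arbitrary quivers: the pure part of the multiplicative BPS cohomology is given by the Kac polynomial.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $Q$ be a finite quiver, with Euler form $\chi(\dd,\ee)=\sum_i\dd_i\ee_i-\sum_a\dd_{s(a)}\ee_{t(a)}$. For $\lambda\in\CC^{Q_0}$, the deformed preprojective algebra $\Pi_{Q,\lambda}$ is the path algebra of the doubled quiver modulo the relation $\sum_a[a,a^*]=\lambda$. In his work on fermionization of cohomological Hall algebras, Davison \cite[Thm.~B]{Dav21} computed the compactly supported cohomology of all of its stacks of representations:
\begin{equation}\label{additive}
\bigoplus_{\dd}\HO_c(\Mst_\dd(\Pi_{Q,\lambda}))\otimes\LL^{\chi(\dd,\dd)}\cong\Sym\Biggl(\bigoplus_{\dd\neq0,\ \lambda\cdot\dd=0}\Kac_\dd\otimes\,\QQ[\LL^{-1}]\Biggr).
\end{equation}
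Here $\LL=\HO_c(\Aone)$, we abbreviate $\QQ[\LL^{-1}]=\bigoplus_{j\geq0}\LL^{-j}$, and $\Sym$ obeys the Koszul sign rule. The generators are $\Kac_\dd=\bigoplus_j(\LL^j)^{\oplus\kac_{Q,\dd,j}}$, where the $\kac_{Q,\dd,j}$ are the coefficients of the Kac polynomial $\kac_{Q,\dd}$. Thus $\lambda$ decides which BPS cohomology groups occur, and has no other effect. In particular, the very singular stacks at $\lambda=0$ and the smooth quiver varieties at generic $\lambda$ are governed by the same groups.

Our subject is the multiplicative preprojective algebra $\Lambda^q$ of Crawley-Boevey and Shaw \cite{CBS06}. It depends on $q\in(\CC^*)^{Q_0}$, and its relation is
\begin{equation}\label{relation}
\prod_{a\in Q_1}(1+aa^*)(1+a^*a)^{-1}=q.
\end{equation}
We allow some of the arrows $a$ to be \emph{marked}, meaning that they are required to be invertible. With this convention the stacks $\Mst_\dd(\Lambda^q)$ include the character stacks of closed and punctured surfaces, and the stacks of microlocal sheaves on nodal curves \cite{BK16}. Taking determinants shows that $\Mst_\dd(\Lambda^q)$ is empty unless $q^\dd=\prod_iq_i^{\dd_i}$ equals $1$.

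The proof of \eqref{additive} uses dimensional reduction, which depends on the linearity of the relation in the arrows $a^*$. The relation \eqref{relation} is neither linear nor homogeneous, and the resulting cohomology is not pure. Moreover, the hyperplane $\lambda\cdot\dd=0$ is replaced by the set $q^\dd=1$, which has $\gcd(\dd)$ connected components, so that varying $q$ is not enough to compare all parameters.

\begin{question}\label{q1}
Does \eqref{additive} have a multiplicative analogue, with generators independent of $q$?
\end{question}
\begin{question}\label{q2}
If so, how are the generators related to Kac polynomials?
\end{question}

We answer both questions for all quivers. We first recall the conjectures that they contain.

\subsection{Character stacks}
Let $Q$ have one vertex and $g$ marked loops. In the variables $A=a$ and $B=1+a^*a$ we find
\[
\Mst_n(\Lambda^q)=\Loc^q_{g,n}=\Bigl\{(A_j,B_j)\in\GL_n^{2g}\ :\ \textstyle\prod_jA_jB_jA_j^{-1}B_j^{-1}=q\Bigr\}\big/\GL_n.
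\]
For $q=1$ this is the stack of local systems on a closed surface of genus $g$. For a primitive $n$th root of unity $\zeta_n$ it is a gerbe over the smooth twisted character variety of \cite{HRV08}. Davison \cite{Dav16} conjectured that the mixed Hodge structure of the former is the symmetric algebra on that of the latter. At the level of Betti numbers this follows from nonabelian Hodge theory for stacks \cite{DHS22} and $\chi$-independence for Higgs bundles \cite{KK21}. The second of these results has recently been extended to all symplectic surfaces \cite{DHKSV26}. This route does not preserve weights, and it is not available for a general quiver.

Attaching legs to the vertex gives the comet-shaped quivers, which describe local systems on punctured surfaces with prescribed semisimple monodromy. For generic eigenvalues, Hausel, Letellier and Rodriguez-Villegas \cite{HLRV11} conjectured a formula for the mixed Hodge polynomial, and Mellit \cite{Mel20} proved its specialisation to Betti numbers. For arbitrary eigenvalues, Scognamiglio \cite{Sco24} computed the E-series. He conjectured a formula for the mixed Poincar\'e series, which has the shape of \eqref{additive} with the polynomials of \cite{HLRV11} as generators.

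\subsection{The purity conjecture}
The \emph{pure part} of a cohomologically graded mixed Hodge structure $H$ is $\pure(H)=\bigoplus_j\gr^W_jH^j$. The purity conjecture of \cite{HRV08,HLRV11} predicts that the pure part of the cohomology of a generic character variety is given by the Kac polynomial of the comet-shaped quiver. The pure part for character varieties is the subject of a recent preprint of Schiffmann and Vasserot \cite{SV26}, and we claim no novelty for that case. For multiplicative quiver varieties of arbitrary quivers, McGerty and Nevins \cite{MN21} proved that the pure part is generated by tautological classes. Their theorem does not determine its size.

\subsection{Main results}
We write $\gr$ for the associated graded of the weight filtration. A mixed Hodge structure $H$ is of Hodge--Tate type if $\gr H$ is a sum of Tate structures.

\begin{thmx}\label{thmA}
Let $Q$ be any marked quiver. For $\dd\neq0$ and $q^\dd=1$ there are finite-dimensional, cohomologically graded mixed Hodge structures $\BPS_\dd(q)$, of Hodge--Tate type, with the following properties.
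\begin{enumerate}
\item For every $q$ there is an isomorphism of $\mathbb{N}^{Q_0}$-graded mixed Hodge structures
\[
\bigoplus_{\dd}\HO_c(\Mst_\dd(\Lambda^q))\otimes\LL^{\chi(\dd,\dd)}\cong\Sym\Biggl(\bigoplus_{\dd\neq0,\ q^\dd=1}\BPS_\dd(q)\otimes\QQ[\LL^{-1}]\Biggr).
\]
\item Up to isomorphism, $\BPS_\dd=\gr\BPS_\dd(q)$ does not depend on $q$. If $q^\dd=q'^\dd=1$ and $q/q'$ has finite order, then $\BPS_\dd(q)\cong\BPS_\dd(q')$ as mixed Hodge structures.
\item For every $q$ and every $\theta\in\QQ^{Q_0}$, the stacks of $\theta$-semistable modules satisfy
\[
\bigoplus_{\theta\cdot\dd=0}\gr\HO_c(\Mst^\theta_\dd(\Lambda^q))\otimes\LL^{\chi(\dd,\dd)}\cong\Sym\Biggl(\bigoplus_{\dd\neq0,\ q^\dd=1,\ \theta\cdot\dd=0}\BPS_\dd\otimes\,\QQ[\LL^{-1}]\Biggr).
\]
\end{enumerate}
\end{thmx}

For a fixed $q$, the integrality theorem for 2-Calabi--Yau categories \cite{DHS23} gives a decomposition of the shape (1) whenever it applies, and this explains our notation. We do not use that theorem. The main content of Theorem \ref{thmA} is (2).

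\begin{thmx}\label{thmB}
Let $Q$ be a quiver in which only loops are marked; there may be no marked arrows at all. Then $\pure(\BPS_\dd)\cong\Kac_\dd$ for every $\dd$.
\end{thmx}

Since $\zeta_n^m\neq1$ for $0<m<n$, the degree $n$ part of Theorem \ref{thmA}(1) at $q=\zeta_n$ identifies $\BPS_n(\zeta_n)$. By (2) this is isomorphic to $\BPS_n(1)$, and we obtain the conjecture of \cite{Dav16}.

\begin{corx}
For every genus $g$ there is an isomorphism of graded mixed Hodge structures
\[
\bigoplus_{n\geq0}\HO_c(\Loc^1_{g,n})\otimes\LL^{(1-g)n^2}\cong\Sym\Biggl(\bigoplus_{n\geq1}\HO_c(\Loc^{\zeta_n}_{g,n})\otimes\LL^{(1-g)n^2}\Biggr).
\]
\end{corx}

In the same way, Theorem \ref{thmA} for comet-shaped quivers shows that Scognamiglio's conjecture for character stacks is equivalent to its generic case. Combined with \cite{Mel20}, it proves his formula at the level of Betti numbers. We do not prove the generic mixed Hodge polynomial formula of \cite{HLRV11}.

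Call $(q,\theta)$ \emph{generic for} $\dd$ if $\dd$ is the only vector $0<\ee\leq\dd$ with $q^\ee=1$ and $\theta\cdot\ee=0$. Such pairs exist for every $\dd$. For them $\Mst^\theta_\dd(\Lambda^q)$ is a $\CC^*$-gerbe over a smooth multiplicative quiver variety $\mathcal{M}$, and the degree $\dd$ part of Theorem \ref{thmA}(3) has a single term.

\begin{corx}
Let $Q$ be as in Theorem \ref{thmB} and let $(q,\theta)$ be generic for $\dd$. Then $\HO_c(\mathcal{M})$ is of Hodge--Tate type, its mixed Hodge polynomial does not depend on $(q,\theta)$, and its pure part is $\Kac_\dd\otimes\,\LL^{1-\chi(\dd,\dd)}$.
\end{corx}

To prove Theorem \ref{thmA} we replace the scalar $q$ by an upper triangular matrix. The possible eigenvalues then form a connected torus, containing every component of $\{q^\dd=1\}$. The central result, Theorem \ref{structure}, describes the cohomology of this larger family at every point of the torus: it is a direct sum of unipotent local systems on subtori, indexed by set partitions. Springer theory brings us back to scalars. For Theorem \ref{thmB} we degenerate \eqref{relation} to the additive relation, and glue a general quiver from comets.

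Two ideas are borrowed. Recovering a divisible dimension vector from the sign component of a Weyl group action goes back to \cite{HLRV13b}. The use of Deodhar's decomposition \cite{Deo85} to control a family of character varieties over the torus of eigenvalues is due to Mellit \cite{Mel19}, who applied it to generic character varieties. Lemma \ref{braid} is a version of his argument.

\section{Multiplicative preprojective algebras and their moduli}

\subsection{Stacks of representations}
A marked quiver is a finite quiver with a chosen subset of arrows. We order the arrows, with the marked loops first. The algebra $\Lambda^q$ is obtained from the path algebra of the doubled quiver by inverting the marked arrows and all $1+aa^*$ and $1+a^*a$, and then imposing \eqref{relation}.

Fix $\dd$, and put $V_i=\CC^{\dd_i}$, $V=\bigoplus_iV_i$ and $G=\prod_i\GL(V_i)$. For an arrow $a$, let $X_a$ be the variety of pairs of linear maps $(a,a^*)$ such that $1+aa^*$ is invertible, and such that $a$ is invertible if it is marked. Put $X=X_\dd=\prod_aX_a$.

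A \emph{half-edge} $h$ is an end of an arrow. We set $g_h=1+aa^*$ if $h$ is the head of $a$, and $g_h=(1+a^*a)^{-1}$ if it is the tail. Let $\mu\colon X\to G$ have as its $i$th component the ordered product of the $g_h$ at $i$. Then $\Mst_\dd(\Lambda^q)=\mu^{-1}(q)/G$. The larger group $G_H$, with one factor $\GL(V_i)$ for each half-edge at $i$, also acts on $X$. Its factor at $h$ conjugates $g_h$ and fixes all the other $g_{h'}$.

The space $X$ is quasi-Hamiltonian with moment map $\mu$ \cite{VdB08,Yam08}. We only use the following consequence \cite[Prop.~4.1]{AMM98}:
\begin{equation}\label{moment}
\text{if $\xi\in\mathfrak{g}$ is trace-orthogonal to the image of $d\mu_x\cdot\mu(x)^{-1}$, then $\xi$ is an endomorphism of $x$.}
\end{equation}

It will be convenient to assume the following condition.
\begin{equation}\tag{R}\label{R}
\text{Every vertex lies on a marked arrow which is not a loop.}
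\end{equation}
This costs nothing in Theorem \ref{thmA}(1),(2). Indeed, for each vertex $i$ add a vertex $i'$ and a marked arrow $a\colon i'\to i$, and put $q_{i'}=1$. Then $\dd_{i'}=\dd_i$, and the relation at $i'$ says that $a^*=0$. Neither the stacks nor the numbers $\chi(\dd,\dd)$ change.

\subsection{Hodge theoretic conventions}
We use mixed Hodge modules \cite{Sai90}, extended to quotient stacks as in \cite{Tub24}. Complexes are bounded above. When a morphism $f\colon Y\to Z$ is understood, we call $f_!\QQ_Y$ the \emph{direct image of} $Y$. It has weights $\leq0$. A stratification of $Y$ presents it as an iterated extension of the direct images of the strata, and passing to an affine space bundle over $Y$ multiplies it by a power of $\LL$.

A \emph{constituent} of a complex $F$ is a complex $S[-j]$, where $S$ is a composition factor of the perverse cohomology ${}^p\Ho^j(F)$. It is pure, of weight $\mathrm{wt}(S)-j$. We write $\Ho(F)$ for the graded sum of the \emph{ordinary} cohomology sheaves of $F$. These also make sense in Saito's category \cite[4.6]{Sai90}, so their stalks are mixed Hodge structures.

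We record a standard fact about equivariant cohomology. Suppose that a cocharacter $\gamma$ of a torus $T$ acts trivially on a $T$-variety $Y$. Then $\HO^{\BM}_T(Y)\cong\HO^{\BM}_{T/\gamma}(Y)[u]$, and hence
\begin{equation}\label{torsionfree}
\text{a character nontrivial on $\gamma$ acts injectively on $\HO^{\BM}_T(Y)$ and surjectively on $\HO_c(Y/T)$.}
\end{equation}

\subsection{Flags and Springer theory}
Let $N$ be the disjoint union of the ordered standard bases of the $V_i$. Let $B=TU\subset G$ be the upper triangular subgroup, with $T=(\CC^*)^N$ and projection $\tau\colon B\to T$. Let $\Wey\subset G$ be the group of permutation matrices, and let $T^\reg\subset T$ be the locus on which it acts freely. The stack $\mu^{-1}(B)/B$ parametrises points $x\in X$ together with a complete flag in each $V_i$, preserved by $\mu(x)$. Our main object is the complex
\[
F_\dd=\bigl(\tau\mu\colon\mu^{-1}(B)/B\to T\bigr)_!\,\QQ\otimes\LL^{\chi(\dd,\dd)-\dim U}.
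\]
It is supported on the connected torus $T'=\{t:\prod_{k\in N}t_k=1\}$. We view $q$ as a central element of $G$.

\begin{lemma}\label{springer}
The complex $F_\dd$ is $\Wey$-equivariant. Over $T^\reg$, the equivariant structure comes from the action of $\Wey$ on $\mu^{-1}(T^\reg U)/B=\mu^{-1}(T^\reg)/T$. The sign component of $\Ho(F_\dd)_q$ is $\HO_c(\Mst_\dd(\Lambda^q))\otimes\LL^{\chi(\dd,\dd)}$.
\end{lemma}
\begin{proof}
The Grothendieck--Springer map $\nu\colon B/B\to(G/G)\times_{T/\Wey}T$ is proper, small and birational. So $\nu_*\QQ$ is a shifted intersection complex, and inherits equivariance from the regular locus \cite{Lus81}. Up to the twist, $F_\dd$ is the pushforward to $T$ with compact supports of $\mu_!\QQ\otimes\nu_*\QQ$. Over $q$, the complex $\nu_*\QQ$ restricts to the Springer sheaf on the translate by $q$ of the unipotent cone. Its sign component is the skyscraper sheaf at $q$ with stalk $\HO^{\mathrm{top}}(G/B)=\LL^{\dim U}$.
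\end{proof}

\subsection{Filtrations}\label{filtrations}
A subset $I\subset N$ spans a graded subspace of $V$, with dimension vector $\dd(I)$. An ordered partition $o=(I_1,\dots,I_k)$ of $N$ gives a filtration of $V$, whose $j$th step is spanned by $I_1\cup\dots\cup I_j$. Let $P=LU_P$ be its stabiliser, and let $\gamma$ be the cocharacter acting with weight $-j$ on $I_j$. We call $o$ \emph{standard} if $B\subset P$.

Let $X^0=\prod_jX_{\dd(I_j)}$ be the fixed locus of $\gamma$. Let $X^+\subset X$ be the closed subvariety on which the filtration is preserved by all $a$ and $a^*$, and by the inverses of the marked arrows. It is the product of $X^0$ with a representation of $L$, whose dimension $r$ satisfies
\begin{equation}\label{numerics}
\chi(\dd,\dd)-\textstyle\sum_j\chi(\dd(I_j),\dd(I_j))=2\dim U_P-r.
\end{equation}

We use Harder--Narasimhan stratifications in two settings. In the \emph{plain} setting the stack is $\mu^{-1}(q)/G$, and the slope of a module of dimension $\ee$ is $\theta\cdot\ee/\sum_i\ee_i$. In the \emph{flagged} setting the stack is $\mu^{-1}(B)/B$, and we use parabolic stability. Namely, we choose very general weights $\theta\in\mathbb{R}^N$, decreasing along the basis of each $V_i$. The flags induced on a subrepresentation jump at a subset $I\subset N$, and its slope is the average of $\theta$ over $I$. The strata are then indexed by the partitions of $N$, with parts ordered by decreasing slope.

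A stratum has the form $S^+/P$ in the plain setting and $S^+/(P\cap B)$ in the flagged setting. Here $S^0\subset X^0$ is the product of the semistable loci, and $S^+$ consists of the points of $X^+$ over $S^0$ with $\mu=q$, respectively $\mu\in B$.

\begin{lemma}\label{HN}
The map $S^+\to S^0$ is an iterated affine space bundle. Its rank is $r-\dim U_P$ in the plain setting and $r-\dim U_P+\dim(U_P\cap B)$ in the flagged setting.
\end{lemma}
\begin{proof}
Decompose $x=x_0+x_1+\cdots$ and $\mu(x)\mu(x_0)^{-1}=1+y_1+y_2+\cdots$ by $\gamma$-weight. Put $D=d\mu_{x_0}\cdot\mu(x_0)^{-1}$. Then $y_s-D(x_s)$ depends only on $x_0,\dots,x_{s-1}$. The equations of $S^+$ are $y_s=0$, respectively $y_s\in\mathfrak{b}$. So it suffices to show that $D$ maps the weight $s$ part onto $\mathfrak{g}_s$, respectively onto $\mathfrak{g}_s/(\mathfrak{g}_s\cap\mathfrak{b})$.

A linear form killing the image is an element $\xi$ of $\mathfrak{g}_{-s}$, respectively of $\mathfrak{g}_{-s}\cap\mathfrak{b}$. By \eqref{moment} it is an endomorphism of $x_0$. Its components are morphisms from semistable objects to semistable objects of smaller slope, so $\xi=0$.
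\end{proof}

By \eqref{numerics}, once we include the normalising powers of $\LL$, the cohomology (or direct image) of a stratum is the product of those of its semistable factors, with no further twist.

\section{Toric complexes and proofs of main results}

\subsection{Toric complexes}
In this subsection $G$ is any product of general linear groups. For a partition $\pi$ of $N$ put
\[
T_\pi=\Bigl\{t\in T\ :\ \textstyle\prod_{k\in I}t_k=1\text{ for all }I\in\pi\Bigr\}.
\]
This is a connected torus. Its cocharacter lattice is generated by the differences $\epsilon_k-\epsilon_l$ of basis vectors with $k$ and $l$ in the same part. We use repeatedly that a homomorphism of tori which is surjective on cocharacters is the projection of a product.

A complex $F$ on $T$ is \emph{toric} if each of its constituents is a shifted Tate twist of some $\QQ_{T_\pi}$. Toric complexes are closed under cones and direct summands. We define their multiplicity spaces by
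\[
\bigoplus_j\gr{}^p\Ho^j(F)[-j]=\bigoplus_\pi m_\pi(F)\otimes\QQ_{T_\pi}.
\]
Each $m_\pi$ is a cohomological functor, and can be computed on any open set meeting $T_\pi$.

Given a colouring of $N$, a partition is \emph{linked} if one of its parts contains two colours. A toric complex is linked if only linked partitions occur in it.

For a bounded conjugation-equivariant complex $K$ on $G$, put $\Res K=\tau_!(K|_B)$. We call $K$ toric, or linked, if $\Res K$ is. The right adjoint of $\Res$ is parabolic induction $\Ind$. Up to shift and twist, $\Ind\QQ_{T_\pi}$ is the direct image of $G\times_BT_\pi U\to G$.

\begin{lemma}\label{generation}
If $K$ is toric, then each constituent of $K$ is a summand of a shifted Tate twist of $\Ind\QQ_{T_\pi}$, for some $\pi$ occurring in $\Res K$.
\end{lemma}
\begin{proof}
Both $\Res$ and $\Ind$ are exact for the perverse t-structure \cite{BYD21}.

Moreover $\Res$ kills no nonzero complex $K'$. To see this, let $s\in T$ have centraliser $Z$. If $(\Res K')_s=0$, then the tensor product of $K'$ with the Springer sheaf of $Z$ has no compactly supported equivariant cohomology on the translate by $s$ of the unipotent cone of $Z$. Since $Z$ is a product of general linear groups, its Springer sheaf contains the intersection complex of every unipotent orbit $O$. By induction on orbits, $\HO_c(sO/Z,K')=0$ for all $O$. Stabilisers are connected, so this forces $K'|_{sO}=0$.

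We may therefore assume that $K$ is simple, and that $\Res K$ has a quotient which is a twist of $\QQ_{T_\pi}[\dim T_\pi]$. By adjunction $K$ embeds in the induced object, which is semisimple by the decomposition theorem.
\end{proof}

\begin{lemma}\label{braid}
Let $w_0,\dots,w_p\in\Wey$ have product $1$, and let
\[
Z=\{(v_1,\dots,v_p)\in U^p\ :\ w_0v_1w_1\cdots v_pw_p\in B\}.
\]
Map $Z$ to $T$ by the diagonal part of this product. Then the direct image of $Z$ is toric.
\end{lemma}
\begin{proof}
We ignore powers of $\LL$. For a monomial matrix $n$, let $\Delta(\pi,n)$ be the direct image of $U\times T_\pi\times U\to G$, $(u,t,u')\mapsto utnu'$. Write $\Delta(n)$ when all parts of $\pi$ are singletons. The complex in question is the restriction to $T$ of the convolution $\Delta(w_0)*\dots*\Delta(w_p)$.

Let $s\in\Wey$ be a simple transposition, with root $\alpha$ and root subgroup $x_\alpha$. Then $\Delta(\pi,n)*\Delta(s)$ is the direct image of $(u,t,z,u')\mapsto utn\,x_\alpha(z)\,su'$. If $n\alpha>0$ we absorb $x_\alpha(z)$ into $u$ and get $\Delta(\pi,ns)$. In particular each $\Delta(w_j)$ is a convolution of objects $\Delta(s)$.

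If $n\alpha<0$, the locus $z=0$ contributes $\Delta(\pi,ns)$. For $z\neq0$ we use $n\,x_\alpha(z)\,s=ns\,x_{-\alpha}(z)$ and
\[
\begin{pmatrix}1&0\\z&1\end{pmatrix}=\begin{pmatrix}1&z^{-1}\\0&1\end{pmatrix}\begin{pmatrix}z^{-1}&0\\0&z\end{pmatrix}\bar s\begin{pmatrix}1&z^{-1}\\0&1\end{pmatrix},\qquad\bar s=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
As $ns\alpha>0$, the outer factors can be absorbed into $u$ and $u'$. Let $\pi'$ be obtained from $\pi$ by merging the parts that contain the two indices of the root $n\alpha$. The resulting map $T_\pi\times\CC^*\to T_{\pi'}$ is surjective on cocharacters. So the locus $z\neq0$ contributes $\Delta(\pi',ns\bar s)$, tensored with the cohomology of a torus.

Put $G_\pi=\prod_{I\in\pi}\SL(\CC^I)$. Since $\det\bar s=1$, induction shows that $\Delta(s_1)*\dots*\Delta(s_l)$ is an iterated extension of shifted twists of objects $\Delta(\pi,n)$ with $n\in G_\pi s_1\cdots s_l$. In our case $s_1\cdots s_l=1$. Such an object restricts to zero on $T$ unless $n\in T\cap G_\pi=T_\pi$, and in that case it restricts to $\QQ_{T_\pi}$.
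\end{proof}

\begin{lemma}\label{fusion}
Let $K$ be a toric complex on $G\times\GL_n\times\GL_n$, and let $f$ be the map to $G\times\GL_n$ that multiplies the last two factors. Then $f_!K$ is toric. Suppose that each general linear factor has a single colour, and that the two copies of $\GL_n$ have the same colour. If $K$ is linked, then so is $f_!K$.
\end{lemma}
\begin{proof}
By Lemma \ref{generation} we may take $K=\Ind\QQ_{T_\pi}$. Stratify the flag variety by Schubert cells, indexed by triples $(w_0,w_1,w_2)$. Over such a cell, up to affine space factors, the three group elements are parametrised as
\[
g_j=u_jw_jt_jv_jw_j^{-1}u_j^{-1}\qquad(j=0,1,2),
\]
with $u_j,v_j$ upper unitriangular and $(t_0,t_1,t_2)\in T_\pi$. To compute $\Res f_!K$ we require $g_0$ and $g_1g_2$ to be upper triangular.

The first condition confines $v_0$ to an affine space. In the second, put $v=u_1^{-1}u_2$, and move $t_1$ and $t_2$ to the left by rescaling the unipotent variables. We obtain, up to affine space factors, the variety $T_\pi\times Z$, where
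\[
Z=\{(v_1,v,v_2)\ :\ w_1v_1w_1^{-1}\,v\,w_2v_2w_2^{-1}\text{ is upper triangular}\}.
\]
It maps to the maximal torus by $\bigl(w_0(t_0),\,w_1(t_1)w_2(t_2)\,\tau(z)\bigr)$, where $\tau(z)$ is the diagonal part of the displayed product.

By Lemma \ref{braid} we may replace $Z$ by tori $T_\sigma$. The permutations $w_j$ define a colour-preserving surjection from the index set of $G\times\GL_n^2$ to that of $G\times\GL_n$. Let $\pi'$ be the partition generated by $\sigma$ and the images of the parts of $\pi$. Then $T_\pi\times T_\sigma$ maps to $T_{\pi'}$, surjectively on cocharacters, so its direct image is a sum of shifted twists of $\QQ_{T_{\pi'}}$. If $\pi$ is linked then so is $\pi'$.
\end{proof}

\subsection{A substitute for dimensional reduction}
For a partition $\pi$ of $N$, let $F_\pi=\boxtimes_{I\in\pi}F_{\dd(I)}$. This is a complex on $T$ supported on $T_\pi$. If $o$ is a standard ordering of $\pi$, then $X^+\cap\mu^{-1}(B)$ is a $B$-stable vector bundle over $X^0\cap\mu^{-1}(B)$. By \eqref{numerics}, restriction to this closed subvariety defines a morphism
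\[
\rho_o\colon F_\dd\to F_\pi.
\]
An arbitrary ordered partition $o$ is moved to a standard one by a unique element of $\Wey$ that preserves the order within each part. We use this element and Lemma \ref{springer} to define $\rho_o$ in general. Over $T^\reg$ it is always given by restriction to $X^+\cap\mu^{-1}(T^\reg)$.

The next proposition shows that the singularities of $F_\dd$ are accounted for by reducible representations. Since $\mu$ is not proper, this includes a statement about its behaviour at infinity.

\begin{proposition}\label{restriction}
Assume \eqref{R}. The complex $F_\dd$ is toric, and $m_\pi(\rho_o)$ is an isomorphism for every ordering $o$ of every partition $\pi$.
\end{proposition}
\begin{proof}
We may assume that $o=(I_1,\dots,I_k)$ is standard. Give the elements of $I_j$ the colour $j$. We show that the direct image of $\mu^{-1}(B)$ on $T$ is toric, and that the direct image of $\mu^{-1}(B)\setminus X^+$ is linked. Passing to the quotients by $B$ only tensors constituents with $\HO_c(\mathrm{pt}/B)$, up to extensions. Since $\pi$ is not linked, the proposition will follow.

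\smallskip
\emph{Step 1: a single arrow.} Let $\tilde X_a\subset X_a$ be the locus where $aa^*$ and $a^*a$ are upper triangular. Map it to the product of the tori at its two half-edges, by the diagonal parts of the $g_h$.

Stratify $\tilde X_a$ by the orbit of $a$ under the two Borel subgroups. Each orbit is the product of a torus and an affine space, and contains a partial permutation matrix $m$. By Gaussian elimination, the stratum is the product of the orbit with the fibre over $a=m$. On this fibre, triangularity sets some entries of $a^*$ to zero, and leaves the entries $a^*_{l,m(l)}$ free. The diagonal entries of the two $g_h$ are $1+a^*_{l,m(l)}$ in position $m(l)$, its inverse in position $l$, and $1$ elsewhere. So the fibre is the product of an affine space with $T_\sigma$, where the parts of $\sigma$ are the pairs $\{l,m(l)\}$ and singletons. Thus $\tilde X_a$ has toric direct image.

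We claim that $\tilde X_a\setminus X_a^+$ has linked direct image. On the strata where $a$ fails to preserve the filtration, or $a$ is marked and $a^{-1}$ fails to, some pair $\{l,m(l)\}$ has two colours. If $a$ is marked there is nothing more to check, since $a^*=a^{-1}(aa^*)$.

If $a$ is unmarked, there remains the locus where $a$ preserves the filtration and $a^*$ does not. We stratify it by the orbit of $a^*$ instead. Now $a^*=m$ sends some $l$ to an index of larger colour, and the conditions on $a$ again set some entries to zero. The entry $a_{l,m(l)}$ is free whenever the colour of $l$ is at most that of $m(l)$. So the fibre has the same form as before, with $\sigma$ linked. This proves the claim.

\smallskip
\emph{Step 2: all $g_h$ lie in $P$.} Let $X_a^P\subset X_a$ be the locus where both $g_h$ preserve the filtration, and put $X^P=\prod_aX_a^P\supset X^+$. Map $X_a^P$ to the product of the Levi subgroups at its half-edges. Applying $\Res$ to its direct image gives the direct image of $\tilde X_a$. By Step 1, $X_a^P$ has toric direct image and $X_a^P\setminus X_a^+$ has linked direct image. Hence $X_a^+$ has toric direct image as well.

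Stratifying $X^P\setminus X^+$ by the first arrow not in $X_a^+$, we see that its direct image on the Levi subgroup of $G_H$ is linked. Each general linear factor of this Levi subgroup has a single colour. We now multiply the $g_h$ at each vertex, applying Lemma \ref{fusion} repeatedly, and then apply $\Res$ from $L$ to $T$. It follows that $X^P\cap\mu^{-1}(B)$ has toric direct image, and that $(X^P\setminus X^+)\cap\mu^{-1}(B)$ has linked direct image. The case $k=1$ shows that $\mu^{-1}(B)$ has toric direct image.

\smallskip
\emph{Step 3: some $g_h$ does not lie in $P$.} By Step 2 the direct image of $\mu^{-1}(B)\setminus X^P$ is toric. We must show that it is linked. Order the vertices. Stratify this variety by the first vertex $i$ at which some $g_h\notin P$, the first such half-edge $h$ at $i$, and the Bruhat cell $BwB$ containing the partial product $g_{\leq h}$ at $i$. Note that $w\notin L$.

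Conjugation by $U$ identifies such a stratum with the product of an affine space and the slice $\{g_{\leq h}\in Bw\}$, compatibly with the maps to $T$. On the slice, the product of the remaining factors at $i$ lies in $w^{-1}B$. Let a diagonal matrix $s\in\GL(V_i)$ act through $G_H$, on the half-edges at $i$ up to and including $h$, and on no others. This preserves the slice, and multiplies $\tau\mu$ by $s\,w(s)^{-1}$. Hence the support of every constituent of the direct image of the stratum is invariant under these translations. As $w\notin L$, they do not all lie in $T_\pi$. A torus $T_\sigma$ invariant under them is not contained in $T_\pi$, which means that $\sigma$ is linked.
\end{proof}

We next remove the dependence on the ordering.

\begin{lemma}\label{signs}
Assume \eqref{R}. There are morphisms $\rho_\pi\colon F_\dd\to F_\pi$ such that $m_\pi(\rho_\pi)$ is an isomorphism, and such that $w\rho_\pi w^{-1}=\pm\rho_{w\pi}$ over $T^\reg$ for all $w\in\Wey$. The sign is $+1$ if $w$ preserves each part of $\pi$. It is $\sgn(w)$ if $w$ exchanges two parts in an order-preserving way and fixes all other indices.
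\end{lemma}
\begin{proof}
We may assume that $X^0\neq\emptyset$. By \eqref{R} no part of $\pi$ is a singleton, so $T_\pi$ meets $T^\reg$, and we can work over $T^\reg$.

Put $Y=\mu^{-1}(T^\reg)$ and $Y^0=Y\cap X^0$. Let $\rho^0$ be the restriction map from the direct image of $Y/T$ to that of $Y^0/T$. It does not depend on an ordering. For an ordering $o$, let $e_X(o)$ and $e_U(o)$ be the products of the weights of $T$ on the fibre of $X^+\to X^0$ and on $\mathrm{Lie}(U_P)$.

Conjugation identifies $\mu^{-1}(T^\reg U_P)$ with $U_P\times Y$. This variety contains the vector bundle $X^+|_{Y^0}$. We can restrict from it to $Y^0$ either through this vector bundle or through $Y$. Restriction to a zero section is multiplication by the Euler class, so
\[
e_X(o)\,\rho_o=e_U(o)\,\rho^0.
\]

Exchanging two adjacent parts in $o$ replaces the weights joining them by their negatives. So $e_X$ and $e_U$ are independent of $o$ up to sign. Fix an ordering $o_0$, and define $\epsilon(o)=\pm1$ by $(e_X/e_U)(o)=\epsilon(o)\,(e_X/e_U)(o_0)$. All our maps commute with $\HO(\mathrm{pt}/T)$, so $(\epsilon(o)\rho_o-\rho_{o_0})\,e_X(o_0)=0$.

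By Proposition \ref{restriction} we have $m_\pi(F_\dd)\cong m_\pi(F_\pi)$, and the latter is the associated graded of a general stalk of $F_\pi$. By \eqref{torsionfree}, $e_X(o_0)$ acts surjectively on it. Therefore the maps $\epsilon(o)\rho_o$ all induce the same isomorphism on $m_\pi$. We let $\rho_\pi$ be their average.

Since $w\rho_ow^{-1}=\rho_{wo}$, we get $w\rho_\pi w^{-1}=\pm\rho_{w\pi}$. If $w\pi=\pi$, the sign is the one by which $w$ acts on $e_X/e_U$. It is $+1$ if $w$ preserves each part. Suppose that $w$ exchanges two parts of dimension vector $\ee$, which we may take to be adjacent. Then $w$ acts on $e_X$ by $(-1)^{2\sum_a\ee_{s(a)}\ee_{t(a)}}=1$, and on $e_U$ by $(-1)^{\sum_i\ee_i^2}=\sgn(w)$.
\end{proof}

Knowing the constituents of a complex does not usually determine its stalks, since they may cancel. The existence of the maps $\rho_\pi$ prevents this.

\begin{theorem}\label{structure}
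Assume \eqref{R}. For each $\dd\neq0$, the restriction of $\Ho(F_\dd)$ to a dense open subset of $T'$ extends to a graded, $\Wey$-equivariant, admissible variation of mixed Hodge structure $\VV_\dd$ on $T'$, such that $\gr\VV_\dd$ is constant and Tate. The maps $\rho_\pi$ induce an isomorphism
\[
\Ho(F_\dd)\cong\bigoplus_\pi\VV_\pi,\qquad\VV_\pi=\boxtimes_{I\in\pi}\VV_{\dd(I)},
\]
where $\VV_\pi$ is extended by zero from $T_\pi$.
\end{theorem}
\begin{proof}
Write $F=F_\dd$ and fix $z\in T$. Using the exponential map, identify a small neighbourhood $\Omega$ of $z$ with a ball in $\mathfrak{t}$. It meets only those $T_\pi$ that contain $z$, and it meets them in linear subspaces. In the rest of this local argument we consider only these $\pi$.

Choose a general flag of affine subspaces of $\mathfrak{t}$ passing very close to the origin, and let $A_c$ be the intersection of $\Omega$ with the subspace of codimension $c$. Then $A_c\cap T_\pi$ is empty if $\dim T_\pi<c$, and is nonempty and convex otherwise. If $\dim T_\pi=c$, it is a general point $t_\pi$ of $T_\pi$.

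Put $\Phi_c(E)=\HO(A_c,A_{c+1};E)$. Then $\Phi_c(\QQ_{T_\pi})$ is $\QQ$ if $\dim T_\pi=c$, and is zero otherwise. So $\Phi_c$ kills every toric complex in which no $T_\pi$ of dimension $c$ occurs. By Lemma \ref{signs}, this applies to the cone of $F\to\bigoplus_{\dim T_\pi=c}F_\pi$. The support of the target misses $A_{c+1}$. Hence the composition
\begin{equation}\label{split}
\Phi_c(F)\longrightarrow\HO(A_c,F)\longrightarrow\bigoplus_{\dim T_\pi=c}\Ho(F_\pi)_{t_\pi}
\end{equation}
is an isomorphism. Its first arrow is therefore injective, and we obtain short exact sequences
\begin{equation}\label{ses}
0\to\Phi_c(F)\to\HO(A_c,F)\to\HO(A_{c+1},F)\to0.
\end{equation}
Also $\HO(A_0,F)=\Ho(F)_z$, as this holds for each constituent.

Let $j\colon T^\circ\to T'$ be the complement of the smaller tori $T_\pi$. Since $F$ is toric, $j^*\Ho(F)$ is an admissible variation with constant Tate graded pieces. By \eqref{ses}, $\Ho(F)_z$ surjects onto the stalk at a nearby point of $T^\circ$. So the local monodromy of $j^*\Ho(F)$ is trivial near every $z\in T'$. Thus $\VV_\dd=R^0j_*j^*\Ho(F)$ is a variation on all of $T'$, and there is an adjunction map $\Ho(F)\to\VV_\dd$.

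Applying this to each $\dd(I)$ gives morphisms $\kappa_\pi\colon\Ho(F)\to\Ho(F_\pi)\to\VV_\pi$. Parallel transport in $\Omega$ identifies $(\VV_\pi)_z$ with $\Ho(F_\pi)_{t_\pi}$. By \eqref{split}, \eqref{ses} and descending induction on $c$, the $\kappa_\pi$ induce isomorphisms
\[
\HO(A_c,F)\cong\bigoplus_{\dim T_\pi\geq c}(\VV_\pi)_z.
\]
The case $c=0$ proves the theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
For (1) and (2) we may assume \eqref{R}. Over a general point of $T'$ every representation is simple, so $\mu^{-1}(B)/B$ is generically a $\CC^*$-gerbe. The powers of the $\Wey$-invariant class $c_1(\det V)$ split off the cohomology of $\mathrm{pt}/\CC^*$. Hence $\VV_\dd\cong\mathcal{B}_\dd\otimes\QQ[\LL^{-1}]$ for an equivariant variation $\mathcal{B}_\dd$ of finite total rank. If $q^\dd=1$, then $q$ is an $\Wey$-fixed point of $T'$. We define
\[
\BPS_\dd(q)=\text{the sign component of }(\mathcal{B}_\dd)_q.
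\]
It is of Hodge--Tate type.

\begin{proof}[Proof of (1)]
Take the stalk at $q$ in Theorem \ref{structure}. The partitions that contribute are those with $q^{\dd(I)}=1$ for all parts $I$. The identities of Lemma \ref{signs} hold for the maps $\kappa_\pi$ everywhere, because a morphism to a local system on $T_\pi$ is determined by its restriction to a dense open subset.

An $\Wey$-orbit of partitions is specified by the numbers $n_\ee$ of parts with each dimension vector $\ee$. The stabiliser is the semidirect product of the group preserving each part with $\prod_\ee S_{n_\ee}$. By Lemma \ref{signs}, the first group acts on $(\VV_\pi)_q$ in the natural way. The second acts by permuting the tensor factors, twisted by the sign character of $\Wey$. So the contribution of this orbit to the sign component of $\Ho(F_\dd)_q$ is
\[
\bigotimes_\ee\Sym^{n_\ee}\bigl(\BPS_\ee(q)\otimes\QQ[\LL^{-1}]\bigr).
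\]
Summing over orbits and using Lemma \ref{springer} gives (1).
\end{proof}

\begin{proof}[Proof of (2)]
The variation $\gr\mathcal{B}_\dd$ is constant on the connected torus $T'$. Its fibre at any $\Wey$-fixed point is therefore equivariantly isomorphic to its space of global sections. This proves the first assertion.

For the second, suppose that $q^l=q'^l$ with $l\geq1$. Admissible unipotent variations on $T'$ are equivalent to mixed Hodge representations of its rational unipotent fundamental group \cite{HZ87}. The $l$th power map $[l]\colon T'\to T'$ induces an isomorphism of these fundamental groups, so $[l]^*$ is an autoequivalence of the category of such variations. Since $[l]$ commutes with $\Wey$, we have $\mathcal{B}_\dd\cong[l]^*\mathcal{B}'$ for an $\Wey$-equivariant variation $\mathcal{B}'$. Hence the fibres of $\mathcal{B}_\dd$ at $q$ and $q'$ are equivariantly isomorphic.
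\end{proof}

\begin{proof}[Proof of (3)]
We show, following Atiyah and Bott, that the plain Harder--Narasimhan stratification is perfect. Order the strata compatibly with their Harder--Narasimhan polygons. Let $S=G\times_PS^+$ be a stratum, and let $S'$ be the open union of the strata that are earlier in this order, starting with the semistable one. We must show that the boundary map $\HO^{\BM}_G(S')\to\HO^{\BM}_G(S)$ vanishes.

A point fixed by $\gamma$ has polygon on or above that of $S$, so it does not lie in $S'$. By the localisation theorem, $\HO_T^{\BM}(S')$ is killed by a product of characters nontrivial on $\gamma$. On the other hand, restriction to a fibre of $S\to G/P$ and Lemma \ref{HN} give maps
\[
\HO^{\BM}_G(S)\to\HO^{\BM}_T(S)\to\HO^{\BM}_T(S^+)\cong\HO^{\BM}_T(S^0).
\]
The composition is injective, since it is the restriction from $L$ to $T$. By \eqref{torsionfree} its target has no torsion of this kind. So the boundary map vanishes.

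It follows from Lemma \ref{HN} that the associated graded of the left side of (1) is the tensor product, over all slopes, of the corresponding sums for semistable modules. The right side of (1) is also a tensor product over slopes. Such a factorisation of the generating series of Hodge numbers is unique, by induction on $\dd$. Comparing the factors of slope zero proves (3).
\end{proof}

We will also need the following flagged version of (3). Let $F^\theta_\dd$ be the direct image of the stable locus in $\mu^{-1}(B)/B$, normalised in the same way as $F_\dd$.

\begin{lemma}\label{lisse}
Assume \eqref{R}. Every constituent of $F_\dd^\theta$ is a shifted Tate twist of $\QQ_{T'}$.
\end{lemma}
\begin{proof}
By Lemma \ref{HN}, the stratum indexed by $\pi$ contributes $E_\pi=\boxtimes_{I\in\pi}F^{\theta|_I}_{\dd(I)}$ to $F_\dd$. By induction, if $\pi$ has at least two parts, only $T_\pi$ occurs in $E_\pi$. So $F_\dd^\theta$ is toric, and for such $\pi$ there is a long exact sequence relating $m_\pi(F_\dd^\theta)$, $m_\pi(F_\dd)$ and $m_\pi(E_\pi)$.

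If $X^0$ is empty, the last two terms vanish. Otherwise a general point of $T_\pi$ is regular. Near it, every subrepresentation is spanned by a union of parts of $\pi$. There the stratum indexed by $\pi$ is $(X^+\cap\mu^{-1}(T^\reg))/T$, for the ordering $o$ by slope. So the map $m_\pi(F_\dd)\to m_\pi(E_\pi)$ is the isomorphism $m_\pi(\rho_o)$. In both cases $m_\pi(F_\dd^\theta)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
We put everything in a family over the line $\Aone$ with coordinate $\hbar$. Replace $G$ by the group scheme
\[
\GG=\{(Z,\hbar)\in\mathfrak{g}\times\Aone\ :\ 1+\hbar^2Z\text{ is invertible}\},\qquad Z\cdot Z'=Z+Z'+\hbar^2ZZ',
\]
on which $G$ still acts by conjugation. It has smooth subgroup schemes $\TT\supset\TT'\supset\TT_\pi$ corresponding to $T\supset T'\supset T_\pi$.

For a marked loop we use coordinates $(A,A^*)$, with $a=1+\hbar A$ and $1+a^*a=1+\hbar A^*$. The group commutator of these two elements is the point $[A,A^*](1+\hbar A)^{-1}(1+\hbar A^*)^{-1}$ of $\GG$. For every other arrow we replace $(a,a^*)$ by $(\hbar a,\hbar a^*)$. This gives a family of maps $\mu$ with values in $\GG$. It is constant over $\hbar\neq0$, and at $\hbar=0$ it is the additive moment map. The latter also satisfies \eqref{moment}, with $d\mu_x$ in place of $d\mu_x\cdot\mu(x)^{-1}$. So Lemma \ref{HN} holds in the family, with the same proof.

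Call a complex on $\TT$ \emph{good} if each of its constituents is of one of the following two kinds:
\begin{itemize}
\item a shifted Tate twist of some $\QQ_{\TT_\pi}$, of weight $\leq0$;
\item a complex supported on $\hbar=0$, of weight $\leq-2$.
\end{itemize}
This includes the case $N=\emptyset$, where $\TT=\Aone$. Good complexes are closed under extensions, summands, external products over $\Aone$, and shifts and twists that do not increase weights.

Let $E$ be a complex on $\Aone$ of weights $\leq0$, which is constant and of Hodge--Tate type away from $0$. Nearby cycles give a triangle
\begin{equation}\label{specialisation}
\phi(E)\to E_0\to E_1
\end{equation}
relating its stalks at $0$ and $1$. The functor $\phi$ kills constant sheaves and fixes skyscrapers at $0$. So $E$ is good if and only if $\phi(E)$ has weights $\leq-2$. In that case \eqref{specialisation} induces an isomorphism $\pure(\HO(E_0))\cong\pure(\HO(E_1))$.

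\begin{lemma}\label{tori}
If $F$ is a good complex on $\TT$, then the pushforward with compact supports of $F|_{\TT_\pi}$ to $\Aone$ is good.
\end{lemma}
\begin{proof}
Restriction and pushforward with compact supports do not increase weights. This deals with the constituents supported on $\hbar=0$, and we may assume that $F=\QQ_{\TT_\sigma}$.

Form the bipartite graph whose vertices are the parts of $\pi$ and of $\sigma$, and whose set of edges is $N$. The equations of $\TT_\pi\cap\TT_\sigma$ can be solved uniquely for the coordinates on a spanning forest. So this intersection is a fibre product of copies of $\{1+\hbar^2Z\neq0\}\subset\mathbb{A}^2$. The direct image of one copy has constituents $\QQ_{\Aone}\otimes\LL$, $\QQ_{\Aone}[-1]$ and $\QQ_0[-2]$. These have weights $0$, $-1$ and $-2$, so it is good.
\end{proof}

Let $Q^\star$ have a central vertex with $g$ marked loops, and $k-1\geq1$ further vertices, each with one marked arrow to the centre. It satisfies \eqref{R}. Take dimension $n$ at every vertex. Then $X/G$ is the stack of rank $n$ local systems on a surface of genus $g$ with $k$ punctures, and $\mu$ records the inverses of the $k$ local monodromies.

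\begin{lemma}\label{comet}
For the quiver $Q^\star$, the family version of $F_\dd$ is good.
\end{lemma}
\begin{proof}
By Lemma \ref{HN} it suffices to treat the family version of $F_\dd^\theta$, for all $n$. By Lemma \ref{lisse}, its constituents not supported on $\hbar=0$ are constant on $\TT'$.

At $\hbar=0$ the stable flagged moduli spaces are the Nakajima varieties of the comet-shaped quiver with $g$ loops and $k$ legs of dimensions $n-1,\dots,1$, for a generic stability condition. They form a topologically locally trivial family over $\mathrm{Lie}(T')$ \cite[\S4]{Nak94}. Hence the constituents supported on $\hbar=0$ are shifted local systems on $\mathrm{Lie}(T')$. We can therefore test goodness on the identity section of $\TT'$.

Over this section the stable stack is $\mathcal{N}\times\mathrm{pt}/\CC^*$, where $\mathcal{N}\to\Aone$ is smooth by \eqref{moment}. Let $E$ be the direct image of $\mathcal{N}$, and let $\kac$ be the Kac polynomial of the comet-shaped quiver. The Poincar\'e dual of $\HO(E_0)\to\HO(E_1)$ is the specialisation map $\HO(\mathcal{N}_1)\to\HO(\mathcal{N}_0)$. Its target is pure, of dimension $\kac(1)$ \cite{CBVdB04}. The tautological classes extend over $\mathcal{N}$, so by Kirwan surjectivity \cite{MN18} the map
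\begin{equation}\label{kirwan}
\pure(\HO(\mathcal{N}_1))\to\HO(\mathcal{N}_0)
\end{equation}
is surjective.

By Lemma \ref{lisse}, $\mathcal{N}_1$ has the same Hodge numbers as a generic character variety $M$ with $k$ regular semisimple conjugacy classes. This is smooth and affine, of dimension $D$ say. By the curious hard Lefschetz theorem \cite{Mel19},
\[
\gr^W_{D-2j}\HO^{D-2j}(M)\cong\gr^W_{D+2j}\HO^D(M)\qquad(j\geq0).
\]
So the source of \eqref{kirwan} has dimension $\dim\HO^D(M)=\dim\HO^D_c(M)$.

Let $\mathbb{H}(z,w)=\mathbb{H}(w,z)=\mathbb{H}(-z,-w)$ be the polynomial attached to $M$ in \cite{HLRV11}. By \cite{Mel20} we have $\sum_j\dim\HO^j_c(M)\,t^j=t^D\,\mathbb{H}(-1,t)$. By \cite{HLRV13a} we have $\mathbb{H}(0,w)=\kac(w^2)$. Hence $\dim\HO^D_c(M)=\mathbb{H}(-1,0)=\kac(1)$, and \eqref{kirwan} is an isomorphism.

Dually, $\HO^j(E_0)\to\HO^j(E_1)$ is injective, and its cokernel has weights $\leq j-1$. This cokernel is $\HO^{j+1}(\phi(E))$, so $\phi(E)$ has weights $\leq-2$.
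\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
After adding arrows to a new vertex of dimension zero, we may assume that every vertex carries at least two half-edges of unmarked arrows. Let $G'$ be the product of the factors of $G_H$ at all such half-edges, and let $\GG'$ be the corresponding group scheme. Our family of stacks, with fibres $\Mst_\dd(\Pi_{Q,0})$ at $\hbar=0$ and $\Mst_\dd(\Lambda^1)$ at $\hbar=1$, is a fibre product
\[
\mathfrak{E}\times_{\GG'/G'}\mathfrak{V}.
\]
Here $\mathfrak{E}$ is the quotient by $G'$ of the product of the spaces $X_a$ over unmarked arrows, mapped to $\GG'/G'$ by the $g_h$. The stack $\mathfrak{V}$ is a product over the vertices. Its factor at $i$ parametrises the marked loops at $i$, together with group elements $g_h$ for the remaining half-edges at $i$, subject to the relation at $i$.

Let $K_{\mathfrak{E}}$ and $K_{\mathfrak{V}}$ be the direct images of these stacks on $\GG'/G'$. The direct image $E$ of the family on $\Aone$ is the pushforward with compact supports of $K_{\mathfrak{E}}\otimes K_{\mathfrak{V}}$. We show that it is good.

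Up to inversion in some factors of $\GG'$, the map from $\mathfrak{E}$ is $(a,a^*)\mapsto(aa^*,a^*a)$, which does not involve $\hbar$. So $K_{\mathfrak{E}}$ is the restriction to an open set of a complex pulled back from $\mathrm{Lie}(G')$, and it has no constituent supported on $\hbar=0$. Over $\hbar\neq0$ it is toric, by Step 1 of Proposition \ref{restriction}. By Lemma \ref{generation} and intermediate extension, each of its constituents is therefore a summand of a shifted Tate twist of the semisimple complex $\Ind\QQ_{\TT_\pi}$, for some $\pi$, and has weight $\leq0$.

It remains to consider the pushforward of $\Ind\QQ_{\TT_\pi}\otimes K_{\mathfrak{V}}$. By the projection formula, this is the pushforward of $F|_{\TT_\pi}$, where $F$ is the direct image on the maximal torus of the flagged version of $\mathfrak{V}$. Each factor of $\mathfrak{V}$ is the family of stacks $X/G$ for a quiver $Q^\star$, mapped to the group by $\mu^{-1}$. Inversion preserves each $\TT_\sigma$, so $F$ is good by Lemma \ref{comet}. Lemma \ref{tori} now shows that $E$ is good.

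We conclude that
\[
\pure\bigl(\HO_c(\Mst_\dd(\Lambda^1))\bigr)\cong\pure\bigl(\HO_c(\Mst_\dd(\Pi_{Q,0}))\bigr)\qquad\text{for all }\dd.
\]
On graded mixed Hodge structures of weights $\leq0$, the functor $\pure$ commutes with tensor products, and so with $\Sym$. Comparing Theorem \ref{thmA}(1) at $q=1$ with \eqref{additive} at $\lambda=0$, we obtain $\pure(\BPS_\dd)\cong\Kac_\dd$ by induction on $\dd$.
\end{proof}

\section{Further directions}

\subsection{Calculating the BPS cohomology}
Theorems \ref{thmA} and \ref{thmB} attach to every quiver a two-variable refinement of its Kac polynomial with nonnegative coefficients, namely the mixed Hodge polynomial of $\BPS_\dd$. For comet-shaped quivers it should be given by the formula of \cite{HLRV11}. We do not know a formula in general.

\begin{question}
Does $\BPS_\dd$ satisfy the curious hard Lefschetz theorem for every quiver?
\end{question}

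By Theorem \ref{thmB}, a positive answer would imply that the middle Betti number of a generic multiplicative quiver variety is $\kac_{Q,\dd}(1)$.

\subsection{The BPS Lie algebra}
The maps $\epsilon(o)\rho_o$ in the proof of Lemma \ref{signs} agree on $m_\pi$, but they need not be equal. Their duals are products in a flagged cohomological Hall algebra, so their differences are commutators.

\begin{question}
Does Theorem \ref{thmB} identify the BPS Lie algebra of the preprojective algebra with the pure part of the BPS Lie algebra of $\Lambda^1$?
\end{question}

\end{document}
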